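# Finite heat conductivity and at most diffusive transport for disordered lattices in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a pinned harmonic crystal with random masses, placed between two heat baths at distance $N$, carries a mean heat current per unit area of at most $C/N$. This is the upper bound in Fourier's law, in every dimension and at arbitrarily weak disorder. Without pinning the current still tends to zero. For free ends in dimensions $d=2,3$ it is then at least $c(N\log^2N)^{-d/(d+1)}$, so Fourier's law fails. The upper bounds follow from one inequality, which also shows that the mean square displacement of the Anderson model on $\mathbb Z^d$ is at most $Ct$ for all times.

## 1. Introduction

### 1.1 Results

Call a law *$M$-regular* if it has a density $\rho$ supported on an interval $I\subset[-M,M]$, and on $I$ this density is $M$-Lipschitz with $M^{-1}\le\rho\le M$. Call it *regular* if it is $M$-regular for some $M$. Every uniform law, however narrow, is regular.

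Let $\Lambda=\{1,\dots,N\}\times(\mathbb Z/N\mathbb Z)^{d-1}$ with $N\ge3$, and let $\mathcal L\ge0$ be its graph Laplacian. Let $\chi$ be the indicator of the two end faces $F_1,F_N$. The masses $m_x$ are i.i.d. with a regular law supported in $(0,\infty)$. The dynamics is
$$m_x\ddot q_x=-(\Phi q)_x+\chi_x\big(-\lambda\dot q_x+\sqrt{2\lambda T_{x_1}}\,\dot W_x\big),$$
with $\lambda>0$, temperatures $T_1>T_N$, and independent Brownian motions $W_x$. Here $\Phi=\mathcal L+\nu$ (free ends) or $\Phi=\mathcal L+\chi+\nu$ (fixed ends), and $\nu\ge0$ is the pinning. The stationary current per unit area is given by the standard formula [CL, DR]
$$J_N=\frac{T_1-T_N}{\pi N^{d-1}}\int_{\mathbb R}\lambda^2\omega^2\sum_{a\in F_1,\,b\in F_N}\big|(\Phi-\omega^2m-i\lambda\omega\chi)^{-1}_{ab}\big|^2\,d\omega .\tag{1.1}$$
Fourier's law predicts that $J_N$ has order $1/N$.

**Theorem 1 (finite conductivity).** If $\nu>0$, then for every $d\ge1$ and either boundary condition,
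$$\mathbb E J_N\le C\,(T_1-T_N)/N .$$

**Theorem 2 (no pinning).** Let $\nu=0$.

(a) For every $d\geq 1$ and either boundary condition, $\mathbb EJ_N\to0$.

(b) For $d\in\{2,3\}$, free ends and large $N$, $\ \mathbb EJ_N\ge c\,(T_1-T_N)(N\log^2N)^{-d/(d+1)}$.

**Theorem 3 (diffusive upper bound).** Let $H=-\Delta+V$ on $\mathbb Z^d$, where the $V_x$ are i.i.d. with a regular law. For all $t,E\in\mathbb R$ and $0<\eta\le1$,
$$\sum_x|x|^2\,\mathbb E|e^{-itH}(x,0)|^2\le C|t|,\qquad \eta^2\sum_x|x|^2\,\mathbb E|(H-E-i\eta)^{-1}(x,0)|^2\le C .$$

The second bound says that the Kubo–Greenwood conductivity is bounded uniformly in the energy.

To state the underlying inequality, let $\Lambda$ be any product of $d$ paths or cycles, each with vertex set $\{1,\dots,N\}$. Let $H_0$ be real symmetric, with entries $-1$ between neighbours, no other off-diagonal entries, and $|H_0(x,x)|\le2d-\deg x$. Let $\Gamma=\eta+\Gamma'$, where $0<\eta\le1$, $0\le\Gamma'_x\le M$, and $\Gamma'_x=0$ whenever $\deg x=2d$. Write $\mathcal D(f)=\sum_{\text{edges }xy}(f_x-f_y)^2$.

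**Theorem 4 (Ohm's inequality).** Let the $V_x$ be i.i.d. and $M$-regular, and let $G=(H_0+V-i\Gamma)^{-1}$. For every $f:\Lambda\to\mathbb R$,
$$\mathbb E\sum_{a,b}\Gamma_a\Gamma_b|G_{ab}|^2(f_a-f_b)^2\le C(d,M)\,\mathcal D(f).$$

Thus the mean wave transmission is dominated by that of a nearest-neighbour resistor network.

### 1.2 Previous results

Ordered harmonic systems conduct ballistically [RLL]. Whether disorder restores Fourier's law is a classical question [CL, BLR]. For the unpinned chain, Ajanki and Huveneers [AH] proved $\mathbb EJ_N\asymp N^{-3/2}$ for fixed ends, with friction $-\lambda p$. Verheggen [V] obtained $N^{-1/2}$ for Rubin–Greer baths.

For $d\ge2$, Fourier's law is known when reservoirs act in the bulk [BLL]. For Hamiltonian bulk dynamics, the heuristics and simulations of Chaudhuri et al. [C+] predict Fourier's law for the pinned crystal in $d=3$. Their kinetic argument gives the order $N^{-d/(d+1)}$ for the unpinned crystal with free ends. Theorem 1 is the upper half of the first prediction. Theorem 2(b) is the lower half of the second, up to logarithms.

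For the Anderson model, transport is absent at strong disorder and near the spectral edges [FS, AM, ASFH]. At weak disorder, diffusion is known only up to times polynomial in the inverse coupling [ESY, BDH, Fu].

Two recent preprints of OpenAI treat the uniform law. The first [O1] obtains absolutely continuous spectrum in an energy window for $d\ge3$ and weak disorder. It explicitly leaves open the diffusion problem, Problem 3 of Simon [Si]. The second [O2] obtains pure point spectrum for $d=2$, and asserts neither a bound uniform in energy nor dynamical localization.

Theorem 3 proves the upper bound in Simon's problem, in the mean. For $d\ge3$ and fixed weak disorder, I know of no earlier bounds better than the ballistic ones, $\mathbb E J_N\le C$ and $Ct^2$. I do not prove that the conductivity in Theorems 1 and 3 is positive, nor an upper bound matching Theorem 2(b).

### 1.3 Method and credit

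Theorem 4 is trivial if every site absorbs strongly. Replacing an absorbing potential by a real Cauchy variable can only decrease the mean of the left side. This is related to Büttiker's voltage probes [Bü] and to random-phase reservoirs [RK].

A bounded law contains only truncated Cauchy laws. The truncation error is relatively small if the absorber lies at the centre of a narrow resonance. We therefore move the absorbers to rarer and better resonant cells, with summable errors.

This scheme (scattering energy, Cauchy closing, rare resonant cells, successive thinning) appears in [O2], for the uniform law in $d=2$ at a fixed energy. Here it is carried out in every dimension, uniformly in energy, for all test functions, and with baths. No result of [O1, O2] is used. Theorem 2(b) has an independent proof.

In Sections 2–6, $c$ and $C$ depend only on $d$ and $M$. We write $\mathbb E[X;A]=\mathbb E[X1_A]$.

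## 2. The energy as a function of one site

Fix a nonconstant $f$. For a complex potential $z$ with $\operatorname{Im}z\le0$, put
$$G=(H_0+z-i\Gamma)^{-1},\qquad\gamma=\Gamma-\operatorname{Im}z,$$
$$D_y=\sum_b\gamma_b|G_{yb}|^2(f_b-f_y)^2,\qquad\mathcal E=\sum_y\gamma_yD_y .$$
The matrix $G$ is symmetric and satisfies the Ward identity
$$\sum_a\gamma_a|(Gs)_a|^2=\operatorname{Im}\langle s,Gs\rangle,\qquad\text{hence}\qquad\|\gamma^{1/2}G\gamma^{1/2}\|\le1 .\tag{2.1}$$
In particular $\sum_b\gamma_a\gamma_b|G_{ab}|^2\le1$. Also $\mathcal E=\|\gamma^{1/2}G[f,H_0]G\gamma^{1/2}\|_{HS}^2$ and $\|\gamma^{1/2}G\|^2\le1/\eta$. Therefore
$$\mathcal E\le\min(dN^{d+1},\,2\eta^{-2})\,\mathcal D(f).\tag{2.2}$$

Fix a site $y$. Let $G'$ be the Green function with $y$ deleted, extended by zero. The Schur formula gives
$$G_{ab}=G'_{ab}+u\,\phi_a\phi_b,\qquad u=G_{yy}=\frac1{z_y-g}.$$
Here $\phi_y=1$, $\phi=-G'H_0\delta_y$ off $y$, and $g$ does not depend on $z_y$. Put
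$$S_j=\sum_{a\ne y}\gamma_a|\phi_a|^2(f_a-f_y)^j\qquad(j=0,1,2).$$
Then $\operatorname{Im}g=\Gamma_y+S_0$, $\ S_1^2\le S_0S_2$, and $D_y=S_2|u|^2$.

**Lemma 5.** There are $\mathcal E'$ and $\Psi$, independent of $z_y$ and $\Gamma_y$, such that $|\Psi|\le10S_2$ and
$$\mathcal E=\mathcal E'+\operatorname{Re}(\Psi u)-\frac{2S_1^2}{\gamma_y+S_0}\operatorname{Im}u .\tag{2.3}$$

*Proof.* Assume $f_y=0$ and expand $|G_{ab}|^2$. The term quadratic in $u$ is $2|u|^2((\gamma_y+S_0)S_2-S_1^2)$, and $(\gamma_y+S_0)|u|^2=\operatorname{Im}u$. The linear term is $2\operatorname{Re}(u\Psi_0)$, where
$$\Psi_0=\sum_{a,b\ne y}\gamma_a\gamma_b\overline{G'_{ab}}\,\phi_a\phi_b\,(f_a^2+f_b^2-2f_af_b).$$
The mixed term has modulus at most $2S_2$, by (2.1) for $G'$. Since $\overline{G'}\gamma G'=\operatorname{Im}G'$, we have $\overline{G'}\gamma\phi=\operatorname{Im}\phi$. So each of the other two terms has modulus at most $S_2$. Take $\Psi=2\Psi_0-2iS_2$. ∎

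**Lemma 6 (closing an absorber).** Fix $r>0$. For small $\tau$ there is a $\frac12$-Hölder probability density $\sigma_\tau\le1/\tau$, supported in $[-r,r]$, with the following property. For real $v$, with $w=g-v$ and with $D_y$ evaluated at $z_y=v-i\tau$,
$$-C_r\,\tau D_y\le\int\mathcal E|_{z_y=v+s}\,\sigma_\tau(s)\,ds-\mathcal E|_{z_y=v-i\tau}\le C_r\min(1,|w|)\,\tau D_y .$$

*Proof.* The function $\mathfrak s(w)=(-w+\sqrt{w^2-r^2})/r$ maps the upper half-plane to itself, and $|\mathfrak s(w)-i|\le C_r\min(1,|w|)$. Hence
$$\int\frac{\sigma_\tau(ds)}{s-w}=-\frac1{w+\tau\mathfrak s(w)}$$
defines a probability measure. For small $\tau$ we have $|w+\tau\mathfrak s(w)|\ge|w+i\tau|/2$. Stieltjes inversion then gives the stated properties of $\sigma_\tau$.

The mean of $u$ under $\sigma_\tau$ differs from $u_0=-1/(w+i\tau)$ by at most $C_r\tau\min(1,|w|)|u_0|^2$. Insert this in (2.3), where the coefficient of $\operatorname{Im}u$ has modulus at most $2S_2$. The change of $\gamma_y$ from $\Gamma_y+\tau$ to $\Gamma_y$ contributes the further term
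$$-\frac{2S_1^2\,\tau|u_0|^2}{\Gamma_y+S_0}\in[-2\tau D_y,0].\qquad∎$$

## 3. A weighted estimate excluding resonances

Resonances are unlikely, but they can dominate second moments of $G$. This section shows that a definite fraction of a second moment comes from non-resonant configurations, whatever the rest of the system is.

The *Cauchy law with parameter $v-i\tau$* has density $\tau/(\pi((t-v)^2+\tau^2))$. Averaging a bounded holomorphic function on the lower half-plane against it gives the value at $v-i\tau$. Under this law, $e^{i\vartheta}=(t-v-i\tau)/(t-v+i\tau)$ is uniform on the circle.

Let $\mathsf A$ be a complex symmetric matrix whose imaginary part is diagonal and strictly negative. Fix disjoint sets of sites $Q,W$, a number $\kappa>0$ and a vector $s$. For a potential $t$ on $W$ with $\operatorname{Im}t\le0$, put
$$G(t)=(\mathsf A-i\kappa1_Q+t)^{-1},\quad\psi=Gs,\quad\Pi=\kappa\|\psi_Q\|^2,\quad Y=1+i\kappa G_{QQ}.$$
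For vectors $a$ on $Q$, (2.1) gives
$$\operatorname{Re}\langle a,Ya\rangle\ge\|Ya\|^2+\kappa\sum_{x\in W}|\operatorname{Im}t_x|\,|(Ga)_x|^2.\tag{3.1}$$

**Lemma 7.** Let the $t_x$ be independent Cauchy variables with parameters $t_x^0$.

(a) $\mathbb E\Pi\le\Pi(t^0)+\sum_{x\in W}|\operatorname{Im}t^0_x|\,|\psi_x(t^0)|^2$.

(b) If $Z(t)$ is a bounded holomorphic $j\times j$ matrix with $\operatorname{Re}Z\ge0$, then $\mathbb P(\|Z\|\ge b)\le2j\|Z(t^0)\|/b$.

*Proof.* (a) By (2.1),
$$\Pi+\sum_x|\operatorname{Im}t_x||\psi_x|^2=\operatorname{Im}\langle s,\psi\rangle+\langle\psi,(\operatorname{Im}\mathsf A)\psi\rangle.$$
The right side is concave in $\psi$, and $\mathbb E\psi=\psi(t^0)$.

(b) The matrix $X=Z(Z+b)^{-1}$ satisfies $\operatorname{Re}X\ge0$ and
$$2\operatorname{Re}X-1=(Z^*+b)^{-1}(Z^*Z-b^2)(Z+b)^{-1}.$$
So $\operatorname{tr}\operatorname{Re}X\ge\frac12$ when $\|Z\|\ge b$. Finally $\mathbb EX=X(t^0)$ has norm at most $\|Z(t^0)\|/b$. ∎

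**Lemma 8.** Let $n\ge\max(1,|W|)$. Let the $t_x$ be independent Cauchy variables with parameters $t^0_x$, where $\operatorname{Im}t_x^0=-\tau$, each conditioned on an interval $I$ of probability at least $1-1/(20n^2)$. If $\|Y(t^0)\|\le\theta\le1$, then with an absolute constant $C$,
$$\mathbb E\,\Pi\le\frac{Cn^3}\theta\,\mathbb E\big[\Pi;\ \|Y\|\le Cn|Q|\theta\big].$$

*Proof.* A *state* is a vector $t$ each of whose coordinates is either *revealed* (a value in $I$) or *open* (equal to $t_x^0$). Let $\mathbb E_t$ denote expectation with the open coordinates replaced by their random values. Put
$$b=1360\,n|Q|\theta,\qquad\Theta(t)=\mathbb E_t[\Pi;\|Y\|\le b].$$

*Step 1. If $\|Y(t)\|\le34\theta$, then $\Pi(t)\le Cn\,\Theta(t)$.*

We may assume $\Pi(t)>0$. Choose a unit vector $a$ such that $h=\sqrt\kappa\langle a,\psi_Q\rangle$ satisfies $|h(t)|^2=\Pi(t)$. First give the open coordinates their unconditioned Cauchy laws. By subharmonicity, $\mathbb E\log|h|\ge\log|h(t)|$.

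In each coordinate, $h$ is a ratio of two affine functions of $e^{i\vartheta}$. The Fourier series of the logarithm gives $\operatorname{Var}\log|c_1+c_2e^{i\vartheta}|\le\pi^2/12$. So $\operatorname{Var}\log|h|\le n\pi^2/3$ by the Efron–Stein inequality. The one-sided Chebyshev inequality gives
$$\mathbb P\big(\Pi\ge e^{-2}\Pi(t)\big)\ge1/(5n).$$
By Lemma 7(b), $\mathbb P(\|Y\|>b)\le1/(20n)$. Some coordinate falls outside $I$ with probability at most $1/(20n)$. Removing these two events leaves probability at least $1/(10n)$, which conditioning on $I$ only increases.

*Step 2. Exploration.* Call an open site *safe* if revealing it, with any value in $I$, changes $Y$ by at most $\theta/n$ in norm. Starting from $t^0$, reveal safe sites one at a time until none is left.

Each choice depends only on values already revealed, so the remaining variables keep their product law. In the final state $t$ we have $\|Y(t)\|\le2\theta$, and every open site is unsafe. The conditioned product law is at most twice the unconditioned one, so Lemma 7(a) gives
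$$\mathbb E_t\Pi\le2\Pi(t)+2\tau\sum_{x\text{ open}}|\psi_x(t)|^2.\tag{3.2}$$

*Step 3. Unsafe sites.* Fix an open site $x$ in the final state and put $\beta=\kappa\|G_{Qx}\|^2$. By (3.1), $\tau\beta\le2\theta$. Revealing $x$ changes $G$ by $-\alpha G_{\cdot x}G_{x\cdot}$, where
$$\alpha=\frac{2i\tau}{\varrho-e^{i\vartheta}},\qquad\varrho=1+2i\tau G_{xx},\qquad|\varrho|\le1.$$
The resulting changes of $Y$ and $\psi$ satisfy $\|\Delta Y\|=|\alpha|\beta$ and $\kappa\|\Delta\psi_Q\|^2=|\alpha|^2\beta|\psi_x|^2$.

Put $\ell=\min(1,2n\tau\beta/\theta)$, so that $\theta/(2n)\le\tau\beta/\ell\le2\theta$. Since $x$ is unsafe, some admissible angle has $|\varrho-e^{i\vartheta}|<2n\tau\beta/\theta$. Hence $|\varrho-e^{i\vartheta}|\le2\ell$ on an admissible arc of length $\ell$. On at least half of that arc, also $|\varrho-e^{i\vartheta}|\ge\ell/8$.

Thus there is an event $A$ of probability at least $\ell/(4\pi)$ on which $\tau/\ell\le|\alpha|\le16\tau/\ell$. On $A$ the new state $t'$ has $\|Y(t')\|\le34\theta$. Step 1 and the identity $\mathbb E\,\Theta(t')=\Theta(t)$ give
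$$\frac{\theta}{8\pi n}\,\tau|\psi_x(t)|^2\le\mathbb E[\kappa\|\Delta\psi_Q\|^2;A]\le2\Pi(t)+2\mathbb E[\Pi(t');A]\le Cn\,\Theta(t).$$
With (3.2), this yields $\mathbb E_t\Pi\le Cn^3\theta^{-1}\Theta(t)$. Average over the exploration. ∎

## 4. The spectral edges

The next lemma is the usual Lifshitz-tail and fractional-moment argument [AM, ASFH]. We include the proof because of the absorption and the boundary terms.

**Lemma 9.** There is $\varepsilon_*(d,M)>0$ such that Theorem 4 holds whenever $I$ does not meet $[-2d+\varepsilon_*,2d-\varepsilon_*]$.

*Proof.* Let $G^\Omega$ be the Green function of the restriction to $\Omega\subset\Lambda$. Apply Lemma 7(b) to the block of $-iG^\Omega$ on $\{x,y\}$, with Cauchy parameters $-i$. Since $\rho$ is at most $C$ times the standard Cauchy density,
$$\mathbb E_{V_x,V_y}|G^\Omega_{xy}|^{1/2}\le C.\tag{4.1}$$

Suppose $\min I>2d-\varepsilon_*$. Then $H_0+V\ge\mathcal L+(V-\min I)-\varepsilon_*$. Let $\ell$ be a large integer; by (2.2) we may assume $N\ge\ell$. Partition $\Lambda$ into boxes with sides between $\ell$ and $2\ell$.

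Call a box good if $V_x-\min I\ge1/(4M)$ on at least half of its sites. This fails with probability at most $e^{-c\ell}$. On a good box, the Poincaré inequality bounds the Neumann restriction of $\mathcal L+V-\min I$ below by $c\ell^{-2}$. Set $\varepsilon_*=c\ell^{-2}/2$.

Let $B$ and $B^+$ be the balls of radii $\ell^3$ and $\ell^3+1$ about $x$, in graph distance. If all boxes meeting $B$ are good, the Combes–Thomas bound gives $|G_{xu}^{B\cap\Omega}|\le C\ell^2e^{-c\ell}$ for $|x-u|=\ell^3$. Using (4.1) and Cauchy–Schwarz on the complementary event, we get $\mathbb E|G_{xu}^{B\cap\Omega}|^{1/4}\le Ce^{-c\ell}$.

For $y\notin B^+$, two resolvent expansions give
$$G^\Omega_{xy}=\sum G_{xu}^{B\cap\Omega}\,G^\Omega_{u'v}\,G_{v'y}^{\Omega\setminus B^+},$$
summed over edges $uu'$ leaving $B$ and $vv'$ leaving $B^+$. The outer factors are independent of each other and of $V_{u'},V_v$. So
$$F(j)=\sup\{\mathbb E|G^\Omega_{xy}|^{1/4}:\Omega\subset\Lambda,\ |x-y|\ge j\}$$
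satisfies $F(j+\ell^3+2)\le C\ell^{6d}e^{-c\ell}F(j)$. For a large fixed $\ell$, $F$ therefore decays exponentially.

By (2.1), $\Gamma_a\Gamma_b|G_{ab}|^2\le C|G_{ab}|^{1/4}$. Telescoping along shortest paths gives $\sum_{a,b}e^{-c|a-b|}(f_a-f_b)^2\le C\mathcal D(f)$, as required.

If $\max I<-2d+\varepsilon_*$, argue with $-(H_0+V)$, conjugated by $(-1)^{x_1+\dots+x_d}$ in each box. ∎

From now on assume that $I$ meets $[-2d+\varepsilon_*,2d-\varepsilon_*]$.

## 5. Resonant cells

### 5.1 Construction

We need an embedded eigenfunction, in the spirit of von Neumann and Wigner.

**Lemma 10.** There are $r(d,M)>0$ and real functions $v,\varphi$ on $\mathbb Z^d$ such that
$$[v_x-r,v_x+r]\subset I,\qquad\sum_{x'\sim x}\varphi_{x'}=v_x\varphi_x,\qquad\varphi_0=1,\qquad|\varphi_x|\le Ce^{-c|x|}.$$

*Proof.* For a suitable $r$, there is $\alpha\in(-2,2)$ such that $d\alpha\in I$ has distance at least $2r$ from $\partial I\cup\{0,\pm2d\}$. Put $u_{-1}=u_0=1$ and, for $n\ge0$,
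$$Q_n=u_n^2-\alpha u_nu_{n-1}+u_{n-1}^2,\qquad b_n=\frac{u_n(\alpha u_n-2u_{n-1})}{Q_n},$$
$$u_{n+1}=(\alpha-\varepsilon b_n)u_n-u_{n-1}.$$
The form defining $Q_n$ is positive definite, so $b_n$ is bounded. For a small fixed $\varepsilon$ we have $d\varepsilon|b_n|\le r$ and
$$Q_{n+1}=(1-\varepsilon b_n^2)Q_n+\varepsilon^2b_n^2u_n^2\le(1-\varepsilon b_n^2/2)Q_n.$$

If $b_n=0$, then $u_n=0$ or $u_{n+1}=\alpha u_n/2$. In both cases $b_{n+1}\ne0$, because $\alpha\notin\{0,\pm2\}$. By compactness in $\alpha$ and in the direction of $(u_n,u_{n-1})$, we get $b_n^2+b_{n+1}^2\ge c$. So $u_n$ decays exponentially.

Extend $u$ and $b$ by the symmetry $n\mapsto-1-n$. Take $\varphi_x=\prod_ju_{x_j}$ and $v_x=\sum_j(\alpha-\varepsilon b_{x_j})$. ∎

For $k\ge k_0$, with $k_0(d,M)$ large, let $L_k=2^k$ and $\tau_k=e^{-c_0L_k}$. A *cell of level $k$* is a cube
$$B=y+[-L_k/8,L_k/8]^d\subset\{2,\dots,N-1\}^d,\qquad y\in L_k(\mathbb Z+\tfrac12)^d .$$
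The cells of levels $k$ and $k+1$ are pairwise disjoint. Translate $\varphi$ to $y$ and truncate it to the sites of $B$ all of whose neighbours lie in $B$. We choose $c_0$ so small that the result, $\varphi^B$, solves the translated equation of Lemma 10 with an error of norm at most $\tau_k$. This error is supported in $B$.

Let $\pi_B$ be the product over $x\in B\setminus\{y\}$ of the Cauchy laws with parameters $v_{x-y}-i\tau_k$, each conditioned on $I$. Let $\sigma$ be the law $\sigma_{\tau_k}$ translated by $v_0$. Put $\zeta_k=v_0-i\tau_k$, and call $y$ a *port* if $z_y=\zeta_k$. Define a law for $z$ on $B$ by
$$\mu_p=\rho^{\otimes B}+p\,(\delta_{\zeta_k}-\sigma)\otimes\pi_B .$$

At level $k$, the letter $K$ denotes any quantity of the form $\exp(L_k^A)$, where $A$ depends only on $d,M$ and may change from line to line. The one-site densities of $\pi_B$ lie between $c\tau_k$ and $C/\tau_k$ on $I$. Hence, for $p\le1/K$, we have $p\,\sigma\otimes\pi_B\le\frac12\rho^{\otimes B}$. So $\mu_p$ is a probability measure, and it is within a factor $K$ of the product law
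$$\big((1-p)\rho+p\,\delta_{\zeta_k}\big)\otimes\rho^{\otimes B\setminus\{y\}}.\tag{5.1}$$

Let $p,q\le1/K$. Give each cell of level $k$ the law $\mu_p$, each cell of level $k+1$ its law $\mu_q$, and every other site the law $\rho$, all independently. Put
$$e_k(p,q)=\mathbb E\,\mathcal E+\mathcal D(f).$$
Theorem 4 is the statement $e_k(0,0)\le C\mathcal D(f)$. Note that $e_k(0,q)=e_{k+1}(q,0)$.

Let $\mathbb E^B$ be the expectation with the law in the level-$k$ cell $B$ replaced by $\delta_{\zeta_k}\otimes\pi_B$. Differentiating the product measure and using Lemma 6 with $w=g-v_0$ gives
$$-C\sum_B\tau_k\mathbb E^BD_y\le-\partial_pe_k\le C\sum_B\tau_k\mathbb E^B[\min(1,|w|)D_y],\tag{5.2}$$
where $y$ is the centre of $B$. The same holds for $\partial_q$, with cells of level $k+1$.

### 5.2 Removing ports costs little

**Proposition 11.** If $\eta\le\tau_k$, then $-p\,\partial_pe_k\le\tau_k^{1/3}e_k$.

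*Proof.* Write $\tau=\tau_k$ and $n=|B|$, and condition on $z$ outside $B$. We apply Lemma 8 with $Q=\{y\}$, $W=B\setminus\{y\}$, $\kappa=1$ and $z_y=v_0-i$. Then $Y=w/(w+i)$.

When all sites of $W$ are open, $G^{-1}\varphi^B=-i\delta_y+\xi$, where $\xi$ is supported in $B$ and $\|\xi\|\le C\tau$. Thus $\varphi^B=-iG\delta_y+G\xi$. Evaluating at $y$ and using symmetry gives
$$Y=(G\xi)_y=i\,\xi^{\mathsf T}(\varphi^B-G\xi).$$
Since $\|G_{BB}\|\le1/\tau$ by (2.1), we get $|Y(t^0)|\le C\tau$.

The value of $D_y$ at $z_y=v_0-i$ is $S_2/|w+i|^2$. It is a fixed nonnegative combination of the quantities $\Pi$ with sources $s=\delta_b$. Lemma 8 therefore gives
$$\mathbb E^B\frac{S_2}{|w+i|^2}\le\frac{Cn^3}\tau\,\mathbb E^B[S_2;|w|\le Cn\tau]\le Cn^5\tau\,\mathbb E^BD_y,$$
because $D_y=S_2/|w+i\tau|^2$ at a port.

Also $\min(1,|w|)^2D_y\le4S_2/|w+i|^2$. By Cauchy–Schwarz,
$$\mathbb E^B[\min(1,|w|)D_y]\le Cn^{5/2}\tau^{1/2}\,\mathbb E^BD_y.$$
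Insert this in (5.2), use $p\sum_B\tau\mathbb E^BD_y\le\mathbb E\,\mathcal E$, and take $k_0$ large. ∎

### 5.3 The ports control every site

For $|\operatorname{Re}\zeta|\le M$ and $-1\le\operatorname{Im}\zeta<0$, define
$$\Pi_y(\zeta)=|\operatorname{Im}\zeta|\;D_y|_{z_y=\zeta}=\frac{|\operatorname{Im}\zeta|\,S_2}{|\zeta-g|^2}.$$

**Proposition 12.** Let $N\ge4L_k$ and $p_*=\max(p,q)>0$. For all such $\zeta$ and all $0<\eta\le1$,
$$\sum_y\mathbb E\,\Pi_y(\zeta)\le\frac K{p_*}\,e_k(p,q).$$

*Proof.* Fix $y$, and a cube $Q^\circ\subset\{1,\dots,N\}^d$ of side $4L_k$ containing it. This cube contains the centre $y_0$ of a cell with parameter $p_*$. Let $Q$ consist of $Q^\circ$ and its neighbours. Let $W$ be the set of sites outside $Q$ adjacent to $Q$.

In every cell meeting $Q\cup W$, replace the law by (5.1). This changes expectations of nonnegative functions by at most a factor $K$. Condition on $z$ outside $Q\cup W$ and on the set of ports in $W$. The numbers $\gamma_b$ with $b\notin Q$ are then fixed.

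Fix $b\notin Q$ and let $\psi=G\delta_b$. The Schur formula gives
$$\psi_Q=(\mathsf M+z_Q)^{-1}h,\qquad\mathsf M=(H_0-i\Gamma)_{QQ}-(H_0)_{QW}\,G^{\Lambda\setminus Q}_{WW}\,(H_0)_{WQ}.$$
Neither $\mathsf M$ nor $h$ depends on $z_Q$. The last term of $\mathsf M$ vanishes in all rows and columns indexed by $Q^\circ$. Put
$$\tau=\tau_{k+1},\qquad\kappa=\tau^{-2},\qquad\Pi=\kappa\|(\mathsf M-i\kappa)^{-1}h\|^2.$$

*Step 1.* We show that $|\operatorname{Im}\zeta|\,\mathbb E\big[|\psi_y|^2|_{z_y=\zeta}\big]\le K\,\mathbb E\Pi$.

Fix $z_W$ and the set of ports in $Q\setminus\{y\}$. Bound the law of each remaining site of $Q\setminus\{y\}$ by $C$ times the Cauchy law with parameter $-i$. By Lemma 7(a), the average of $|\operatorname{Im}\zeta||\psi_y|^2$ is at most $K\|\tilde\psi_Q\|^2$. Here $\tilde z$ equals $-i$ at those sites and $\zeta$ at $y$.

Let $s$ be supported in $Q$ and let $a=(\tilde Gs)_Q$. By (2.1), $\tau\|a_{Q\setminus y}\|^2\le\|s\|\|a\|$. The equation at a neighbour of $y$ in $Q^\circ$ gives $|a_y|\le C(\|a_{Q\setminus y}\|+\|s\|)$. Hence $\|\tilde G_{QQ}\|\le C/\tau$. The claim follows from
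$$\tilde\psi_Q=\big(1-\tilde G_{QQ}(\tilde z_Q+i\kappa)\big)(\mathsf M-i\kappa)^{-1}h .$$

*Step 2.* We show that $\mathbb E\Pi\le K\,\mathbb E[\|h\|^2;\|\mathsf M\|\le\kappa]$.

Up to a factor $K$, the non-port sites of $W$ have Cauchy laws of width $\tau$, centred at the midpoint of $I$ and conditioned on $I$. We apply Lemma 8 to these sites, with $Y=\mathsf M(\mathsf M-i\kappa)^{-1}$.

When they are open, $\gamma\ge\tau$ on all of $W$. So $\|\mathsf M\|\le C/\tau$ and $\|Y(t^0)\|\le C\tau$. For large $k_0$, Lemma 8 gives $\mathbb E\Pi\le K\,\mathbb E[\Pi;\|Y\|\le\frac12]$. On that event, the identity $\mathsf M=Y(\mathsf M-i\kappa)$ implies $\|\mathsf M\|\le\kappa$. Finally, $\Pi\le\|h\|^2$.

*Step 3.* We show that $p_*\,\mathbb E[\|h\|^2;\|\mathsf M\|\le\kappa]\le K\,\mathbb E[\gamma_{y_0}|\psi_{y_0}|^2]$.

Fix $z_W$ with $\|\mathsf M\|\le\kappa$. With probability at least $p_*/K$, the site $y_0$ is the only port in $Q$. On this event, Cramer's rule gives $\psi_{y_0}=P/\det(\mathsf M+z_Q)$. The denominator has modulus at most $K$. The numerator $P$ is the determinant of $\mathsf M+z_Q$ with column $y_0$ replaced by $h$. It is affine in each of the real variables $z_x$, $x\in Q\setminus\{y_0\}$.

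For $x\in Q$, take a shortest path $S$ from $y_0$ to $x$ whose vertices, except possibly $x$, lie in $Q^\circ$. The matrix $\mathsf M_{SS}$ is tridiagonal with off-diagonal entries $-1$. So the coefficient of $\prod_{u\in Q\setminus S}z_u$ in $P$ equals
$$\pm h_x+\sum_{x'\in S\setminus\{x\}}c_{x'}h_{x'},\qquad|c_{x'}|\le K.$$
These paths have length at most $CL_k$. By induction on the length, $\|h\|$ is at most $K$ times the largest modulus of a coefficient of $P$.

The Gram matrix of $1,z$ in $L^2(\rho)$ is at least $c$. Taking tensor products, $\int|P|^2d\rho^{\otimes}$ is at least $c^{|Q|}$ times the sum of the squared moduli of the coefficients. Since $\gamma_{y_0}\ge\tau$, Step 3 follows.

*Conclusion.* Combine the three steps, multiply by $\gamma_b(f_b-f_y)^2$, and sum over $b\notin Q$. By (2.1), the terms of $\Pi_y(\zeta)$ with $b\in Q$ total at most $(\operatorname{osc}_Qf)^2$. Use also $(f_b-f_y)^2\le2(f_b-f_{y_0})^2+2(\operatorname{osc}_Qf)^2$. We obtain
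$$\mathbb E\,\Pi_y(\zeta)\le\frac K{p_*}\Big(\mathbb E[\gamma_{y_0}D_{y_0}]+(\operatorname{osc}_Qf)^2\Big).$$
The last square is at most $|Q|$ times the part of $\mathcal D(f)$ coming from edges in $Q$. Sum over $y$. Each site $y_0$ and each edge occurs at most $CL_k^d$ times. ∎

Under $\mu_p$, the marginal on $B\setminus\{y\}$ is the product of the laws $\rho$. Hence $\tau_k\mathbb E^BD_y\le K\,\mathbb E\Pi_y(\zeta_k)$. So (5.2) and Proposition 12 give
$$|\partial_pe_k|+|\partial_qe_k|\le\frac{K}{\max(p,q)}\,e_k\qquad(N\ge4L_k).\tag{5.3}$$

We need one cruder bound. Since $\operatorname{Im}g\ge\eta$, we have $\Pi_y(\zeta_k)\le C\eta^{-2}D_y\le C\eta^{-3}\gamma_yD_y$. Therefore
$$|\partial_pe_k|\le Ke_k\qquad(\eta>\tau_k).\tag{5.4}$$

## 6. Proof of Theorem 4

Fix $A\ge3$ so large that $K_k=\exp(L_k^A)$ can serve as every $K$ in Section 5. Put $P_k=K_k^{-2}$ and $s_k=e_k(P_k,0)$. Call the level $k$ *usable* if $\eta\le\tau_k$ and $N\ge4L_k$. If $k_0$ is not usable, (2.2) proves the theorem. So assume that it is usable.

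**The first level.** We show that $s_{k_0}\le C\mathcal D(f)$. Regard $s_{k_0}$ as a function of $\eta\in(0,1]$. At $\eta=1$ it is at most $3\mathcal D(f)$, by (2.2).

We have $\partial_\eta=\sum_y\partial_{\Gamma_y}$ and $\partial_{\Gamma_y}u=iu^2$. In (2.3), differentiating the factor $(\gamma_y+S_0)^{-1}$ makes a nonpositive contribution to $-\partial_{\Gamma_y}\mathcal E$. Let $\mathbb E_y$ be expectation given the other sites and given whether $y$ is a port. Then
$$-\mathbb E_y\partial_{\Gamma_y}\mathcal E\le12S_2\,|\mathbb E_yu^2|.$$
At a port, the right side is at most $C\,\Pi_y(\zeta_{k_0})$.

Otherwise $z_y$ has a conditional density on $I=[j_-,j_+]$ with $\frac12$-Hölder norm at most $C$, since $k_0$ is fixed. Extend this density to $\mathbb R$ by its endpoint values. Using $\int_{\mathbb R}(s-g)^{-2}ds=0$ and $\operatorname{Im}g\ge\eta$, we get
$$|\mathbb E_yu^2|\le C\eta^{-1/2}+C\sum_\pm|j_\pm-g|^{-1}\le C\eta^{-1/2}\Big(1+\sum_\pm\frac\eta{|j_\pm-i\eta-g|^2}\Big).$$
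For $|g|\ge2M$ we use instead $|\mathbb E_yu^2|\le C|g+i|^{-2}$. In both cases,
$$S_2|\mathbb E_yu^2|\le C\eta^{-1/2}\Big(\Pi_y(-i)+\sum_\pm\Pi_y(j_\pm-i\eta)\Big).$$
Proposition 12 now gives $-\partial_\eta s_{k_0}\le C\eta^{-1/2}s_{k_0}$. Since $\eta^{-1/2}$ is integrable, the claim follows.

**From one level to the next.** Let $k$ be usable. Move $(p,q)$ from $(P_k,0)$ to $(0,P_{k+1})$ in three steps.

1. Raise $q$ from $0$ to $P_{k+1}$. By (5.3), $\log e_k$ increases by at most $K_kP_{k+1}/P_k\le P_k$.
2. Lower $p$ from $P_k$ to $P_{k+2}$. By Proposition 11, the increase is at most $\tau_k^{1/3}\log(1/P_{k+2})=2(4L_k)^Ae^{-c_0L_k/3}$.
3. Lower $p$ from $P_{k+2}$ to $0$. By (5.3), the increase is at most $K_kP_{k+2}/P_{k+1}\le P_k$.

These increases are summable in $k$. So $s_k\le C\mathcal D(f)$ at the first unusable level $k$.

**The last level.** If $\eta>\tau_k$, then (5.4) gives $e_k(0,0)\le e^{K_kP_k}s_k\le Cs_k$.

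Otherwise $N<4L_k$. The laws with $p=P_k$ and $p=0$ differ in total variation by at most $N^dP_k$. By (2.2),
$$e_k(0,0)\le s_k+CL_k^{2d+1}P_k\,\mathcal D(f)\le C\mathcal D(f).\qquad∎$$

## 7. Proofs of the upper bounds

**Theorems 1 and 2(a).** The integrand in (1.1) is even in $\omega$. Fix $0<\omega_0<\omega_1$. For $\omega\in[\omega_0,\omega_1]$, apply Theorem 4 with
$$H_0=\Phi-\nu-2d,\qquad V_x=2d+\nu-\omega^2m_x,\qquad\Gamma'=\lambda\omega\chi,\qquad f_x=x_1 .$$
One value of $M$ works for all these frequencies, and $\mathcal D(f)\le N^d$.

The matrix remains invertible at $\eta=0$: a null vector must vanish on the end faces, and then it vanishes layer by layer. Let $\eta\downarrow0$ and use Fatou's lemma. The mean of the integrand in (1.1) is at most $CN^{d-2}$. So these frequencies contribute $O(1/N)$ to $\mathbb EJ_N$.

For $\omega\ge\omega_1$ with $\omega_1$ large, the Neumann series about the diagonal bounds the matrix entries in (1.1) by $C\omega^{-2}2^{-N}$. If $\nu>0$ and $\omega_0$ is small, the matrix is uniformly diagonally dominant for $\omega\le\omega_0$. Its inverse then has entries at most $Ce^{-cN}$ between the faces. This proves Theorem 1.

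If $\nu=0$, the integrand is at most $N^{d-1}$ by (2.1). So $\limsup\mathbb EJ_N\le(T_1-T_N)\,\omega_0$ for every $\omega_0>0$. This proves Theorem 2(a). ∎

**Theorem 3.** Let $E$ range over a fixed bounded interval. Apply Theorem 4 to the restriction of $H-E$ to $\{1,\dots,N\}^d$, with $\Gamma=\eta$ and $f_x=x_1$. Divide by $N^d$ and let $N\to\infty$. By the Combes–Thomas bound, the Green function converges to that of $\mathbb Z^d$ away from the boundary. Fatou's lemma gives
$$\eta^2\sum_xx_1^2\,\mathbb E|G_{x0}|^2\le C.$$
For large $|E|$, the sum equals $\mathbb E\|G[H,X_1]G\delta_0\|^2\le CE^{-4}$, where $X_1$ is the position operator. This proves the resolvent bound.

Let $\mathcal M(t)=\sum_xx_1^2\,\mathbb E|e^{-itH}(x,0)|^2$. Integrating over $E$ and using Plancherel's theorem gives $\int_0^\infty e^{-2\eta s}\mathcal M(s)\,ds\le C\eta^{-2}$. Hence $\int_0^t\mathcal M\le Ct^2$ for $t\ge1$.

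To remove the time average, write $\mathcal M(t)=\mathbb E\|Z(t)\delta_0\|^2$, where
$$Z(t)=\int_0^te^{isH}\,i[H,X_1]\,e^{-isH}ds.$$
Every bounded translation-covariant random operator satisfies $\mathbb E\|Z\delta_0\|^2=\mathbb E\|Z^*\delta_0\|^2$. This norm is therefore invariant under conjugation by $e^{isH}$, and so $\sqrt{\mathcal M}$ is subadditive.

Average $\mathcal M(t)\le2\mathcal M(s)+2\mathcal M(t-s)$ over $s\in[0,t]$ to get $\mathcal M(t)\le Ct$ for $t\ge1$. For $0\le t\le1$ use $\|Z(t)\|\le Ct$. Finally, $\mathcal M$ is even in $t$. ∎

## 8. Proof of Theorem 2(b)

The notation of this section is independent of Sections 2–7. We show that low-frequency plane waves cross the sample coherently.

Fix a large $C_0$, then a small $\delta$, and let $N$ be large. Constants $c,C$ do not depend on $\delta$ or $N$. Put
$$\omega_N=\Big(\frac\delta{N\log^2N}\Big)^{1/(d+1)},\qquad\epsilon_0=\frac{C_0}N.$$
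Let $z=\omega+i\epsilon$ with $\omega_N/2\le\omega\le\omega_N$ and $\epsilon_0\le\epsilon\le\omega$. Define
$$G=(\mathcal L-z^2m-iz\lambda\chi)^{-1},\qquad R=\omega^{d-2}\log N,\qquad\beta=\frac{\omega^3R}\epsilon\le\frac\delta{\log N}.$$
The identity (2.1) holds with $\gamma=2\omega\epsilon m+\lambda\omega\chi$.

**Step 1. Deterministic bounds.** Let $U=(\mathcal L+\omega^2)^{-1}$. For $d=3$, let $g_0=(-\Delta_{\mathbb Z^3})^{-1}(0,0)$ and $\theta_u=1/\min(u_1,N+1-u_1)$. For $d=2$, let $g_0=0$ and $\theta=0$.

By the method of images, $U$ is a sum of reflected and translated copies of the massive Green function of $\mathbb Z^d$. For $d=3$, that function is at most $Ce^{-c\omega|x|}/(1+|x|)$ and equals $g_0+O(\omega)$ at the origin. For $d=2$, it is at most $Ce^{-c\omega|x|}\log\big(2+\frac1{\omega(1+|x|)}\big)$. Since $\omega N\to\infty$,
$$\sum_u(\omega^2+\omega\chi_u)U_{xu}^2\le CR,\qquad\omega^2\sum_uU_{xu}^4\le CR^2,\qquad|U_{uu}-g_0|\le C(R+\theta_u).\tag{8.1}$$

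Put $X=1+R^{-1}\max_{x,y}|G_{xy}-U_{xy}|$. The diagonal matrix $B=G^{-1}-U^{-1}$ satisfies $|B|\le C(\omega^2+\omega\chi)\le C\omega\gamma/\epsilon$. From $G-U=-UBU+UBGBU$, (2.1) and (8.1), we get
$$X\le C\omega/\epsilon,\qquad\omega^2\max_{x,y}|G_{xy}|=o(1),\qquad\omega^4\sum_u|G_{xu}|^2\le C\beta X.\tag{8.2}$$
Also $\partial_\epsilon G=G(2izm-\lambda\chi)G$, so $|\partial_\epsilon G_{xy}|\le CRX/\epsilon$ by (2.1). Hence
$$X(\epsilon)\le CX(4\epsilon)\qquad(4\epsilon\le\omega).\tag{8.3}$$

**Step 2. The effective medium.** Let $\bar m$ and $s^2$ be the mean and variance of the masses. Put
$$\mu=z^2\bar m+z^4s^2g_0,\qquad G^0=(\mathcal L-\mu-iz\lambda\chi)^{-1}.$$
Then $\operatorname{Re}\sqrt\mu\asymp\omega$ and $\operatorname{Im}\sqrt\mu\asymp\epsilon$.

For a transverse momentum $\xi\in(-\pi,\pi]^{d-1}$, let $e(\xi)=\sum_j4\sin^2(\xi_j/2)$. Define $q$ by $2-2\cos q=\mu-e(\xi)$, with $\operatorname{Im}q>0$ and $0<\operatorname{Re}q<\pi$. Then $\operatorname{Re}q\le C\omega$ and $\operatorname{Im}q\ge c\epsilon$. In this mode, the kernel of $G^0$ for $j\le l$ is
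$$g_\xi(j,l)=\frac{ie^{iq(l-j)}}{2\sin q}\,\frac{(1+re^{iq(2j-1)})(1+re^{iq(2N-2l+1)})}{1-r^2e^{2iqN}},\qquad r=\frac{1+iz\lambda-e^{iq}}{1-(1+iz\lambda)e^{iq}} .$$

The coefficient $r$ is bounded. This is clear when $|q|\ge C\omega$. Otherwise $r=(q-z\lambda)/(q+z\lambda)+O(\omega)$, and both $q$ and $z$ lie in the first quadrant. So for large $C_0$ we have $|r^2e^{2iqN}|\le\frac12$, and $|g_\xi|\le C|\mu-e(\xi)|^{-1/2}$. The same formulas give
$$|g_\xi(1,N)|\ge c/\omega,\qquad\max_{j,l}|g_\xi(j,l)|\le C/\omega\qquad(\epsilon=\epsilon_0,\ |\xi|\le c\omega_N).\tag{8.4}$$

The corresponding kernel $U_\xi$ of $U$ is nonnegative. Its entries are at most $C/(|\xi|+\omega)$, and its row sums are $1/(e(\xi)+\omega^2)$. The resolvent identity gives
$$|g_\xi-U_\xi|\le C\omega(|\xi|+\omega)^{-1}|\mu-e(\xi)|^{-1/2}.$$
Moreover,
$$|\mu-e(\xi)|\asymp(|\xi|+\omega)\big(|\sqrt{e(\xi)}-\operatorname{Re}\sqrt\mu|+\epsilon\big).$$
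Since $\epsilon\ge1/N$, the normalized sums over $\xi$ are comparable to integrals. They yield
$$\max_{x,y}|G^0_{xy}-U_{xy}|\le CR,\qquad\omega^4\|G^0\delta_x\|^2\le C\beta,\qquad\|\theta G^0\delta_x\|^2\le C\log N.\tag{8.5}$$
The second bound follows from the first and (2.1). The third, needed only for $d=3$, follows from Parseval's identity in each layer and $N^{-2}\sum_\xi|\mu-e(\xi)|^{-1}\le C\log N$.

**Step 3. The mean of $G$.** Put $V_u=\mu-z^2m_u$, so that $G-G^0=-G^0VG$. Let $G^{(u)}$ be $G$ with $V_u$ set to zero, and let $g=G_{uu}^{(u)}$. Then $(Gb)_u=(G^{(u)}b)_u/(1+V_ug)$ for any vector $b$, and $V_ug=o(1)$ by (8.2). Averaging over $m_u$ alone,
$$\mathbb E_u\frac{V_u}{1+V_ug}=z^4s^2(g_0-g)+O\big(\omega^6(1+|g|^2)\big).$$
We have $|g-G_{uu}|\le C\omega^2|G_{uu}|^2\le C(\omega^2+|G_{uu}-g_0|)$. So by (8.1), the displayed mean has modulus at most $C\omega^4(RX+\theta_u)$, for every value of $m_u$. Cauchy–Schwarz in $u$ gives
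$$|\langle a,(\mathbb EG-G^0)b\rangle|\le C\omega^4\,\mathbb E\Big[\|Gb\|\big(RX\|G^0\bar a\|+\|\theta G^0\bar a\|\big)\Big].\tag{8.6}$$
In particular, (8.2) and (8.5) give $|\mathbb EG_{xy}-G^0_{xy}|\le CR\sqrt\beta\,\mathbb EX^{3/2}$.

**Step 4. Fluctuations.** We use the following consequence of [BBLM, Theorem 2]. Let $F$ be a function of independent variables. Suppose that changing the $u$-th variable changes $F$ by at most $c_u$, which may depend on the configuration. Then for $p\ge2$,
$$\|F-\mathbb EF\|_p\le C\sqrt p\,\Big\|\Big(\sum_uc_u^2\Big)^{1/2}\Big\|_p.$$

For $F=G_{xy}$ we may take $c_u=C\omega^2|G_{xu}G_{uy}|$. Since $|G_{xu}|^4\le16U_{xu}^4+4R^2X^2|G_{xu}|^2$, we get $\sum_uc_u^2\le CR^2(\omega^2+\beta X^3)$. For $p\ge\log N$, taking the maximum over $x,y$ costs only a constant in $L^p$. Combining this with Step 3, (8.3) and (8.5),
$$\|X(\epsilon)\|_p\le C+C\sqrt p\,\omega+C\sqrt{p\beta}\;\|X(4\epsilon)\|_{3p/2}^{3/2}.$$

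We iterate in both $\epsilon$ and $p$, a device from [CMS]. Let $\epsilon_j=4^j\epsilon_0$ and $p_j=(3/2)^j\log N$, for as long as $\epsilon_j\le\omega$. Then $p_j\beta(\epsilon_j)\le\delta$ and $p_j\omega^2\le(\omega N)^{0.3}\omega^2\log N\le1$. At the last $j$, (8.2) gives $X\le C$. For small $\delta$, downward induction gives $\|X(\epsilon_0)\|_2\le C$.

**Step 5. The current.** Let $a_\xi$ and $b_\xi$ be the normalized plane waves of momentum $\xi$ on $F_1$ and $F_N$, with $|\xi|\le c\omega_N$. Take $\epsilon=\epsilon_0$. By (2.1), $\|Gb_\xi\|^2$ and $\|G^0\bar a_\xi\|^2$ are at most $C/(\omega^2\epsilon_0)$. By (8.4), $\|\theta G^0\bar a_\xi\|\le C/\omega$. So the right side of (8.6) is at most
$$C\beta/\omega+C\omega^2\sqrt N\,1_{d=3}=o(1/\omega).$$
Put $h_\xi(z)=z\langle a_\xi,G(z)b_\xi\rangle$. By (8.4), $|\mathbb Eh_\xi(\omega+i\epsilon_0)|\ge c$ for all $\omega\in[\omega_N/2,\omega_N]$.

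The rational function $h_\xi$ vanishes at infinity. It is bounded by $1/\lambda$ in the upper half-plane, because $-\operatorname{Im}(z^{-1}G^{-1})\ge\lambda\chi$ there. So it belongs to the Hardy space $H^2$, and
$$\mathbb E\int_{\mathbb R}|h_\xi(\omega)|^2d\omega\ge\mathbb E\int_{\mathbb R}|h_\xi(\omega+i\epsilon_0)|^2d\omega\ge c\,\omega_N .$$
There are at least $c(\omega_NN)^{d-1}$ such momenta. Bessel's inequality in (1.1) gives $\mathbb EJ_N\ge c\,(T_1-T_N)\,\omega_N^d$. ∎

## References

- [AH] O. Ajanki, F. Huveneers, *Rigorous scaling law for the heat current in disordered harmonic chain*, arXiv:1003.1076.
- [AM] M. Aizenman, S. Molchanov, *Localization at large disorder and at extreme energies: an elementary derivation*, Comm. Math. Phys. 157 (1993).
- [ASFH] M. Aizenman, J. Schenker, R. Friedrich, D. Hundertmark, *Finite-volume fractional-moment criteria for Anderson localization*, Comm. Math. Phys. 224 (2001).
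- [BBLM] S. Boucheron, O. Bousquet, G. Lugosi, P. Massart, *Moment inequalities for functions of independent random variables*, Ann. Probab. 33 (2005).
- [BDH] A. Black, R. Drogin, F. Hernández, *Self-consistent equations and quantum diffusion for the Anderson model*, preprint (2025).
- [BLL] F. Bonetto, J. Lebowitz, J. Lukkarinen, *Fourier's law for a harmonic crystal with self-consistent stochastic reservoirs*, J. Stat. Phys. 116 (2004).
- [BLR] F. Bonetto, J. Lebowitz, L. Rey-Bellet, *Fourier's law: a challenge to theorists*, in Mathematical Physics 2000.
- [Bü] M. Büttiker, *Role of quantum coherence in series resistors*, Phys. Rev. B 33 (1986).
- [C+] A. Chaudhuri, A. Kundu, D. Roy, A. Dhar, J. Lebowitz, H. Spohn, *Heat transport and phonon localization in mass-disordered harmonic crystals*, arXiv:0902.3350.
- [CL] A. Casher, J. Lebowitz, *Heat flow in regular and disordered harmonic chains*, J. Math. Phys. 12 (1971).
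- [CMS] C. Cacciapuoti, A. Maltsev, B. Schlein, *Bounds for the Stieltjes transform and the density of states of Wigner matrices*, Probab. Theory Related Fields 163 (2015).
- [DR] A. Dhar, D. Roy, *Heat transport in harmonic lattices*, arXiv:cond-mat/0606465.
- [ESY] L. Erdős, M. Salmhofer, H.-T. Yau, *Quantum diffusion for the Anderson model in the scaling limit*, Ann. Henri Poincaré 8 (2007).
- [FS] J. Fröhlich, T. Spencer, *Absence of diffusion in the Anderson tight binding model for large disorder or low energy*, Comm. Math. Phys. 88 (1983).
- [Fu] H. Fu, *Quantum diffusion and the block-size crossover in the block Anderson model*, arXiv:2611.00598.
- [O1] OpenAI, *Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least three*, preprint, github.com/openai/math (2026).
- [O2] OpenAI, *Pure-point spectrum for the two-dimensional Anderson model at every positive disorder*, preprint, github.com/openai/math (2026).
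- [RK] D. Roy, N. Kumar, *Random-phase reservoir and a quantum resistor: the Lloyd model*, arXiv:0705.2815.
- [RLL] Z. Rieder, J. Lebowitz, E. Lieb, *Properties of a harmonic crystal in a stationary nonequilibrium state*, J. Math. Phys. 8 (1967).
- [Si] B. Simon, *Schrödinger operators in the twenty-first century*, in Mathematical Physics 2000.
- [V] T. Verheggen, *Transmission coefficient and heat conduction of a harmonic chain with random masses*, Comm. Math. Phys. 68 (1979).
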